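# FUSION RULES AND THREE-POINT SUMS FOR THE COMPACTIFIED TRIGONOMETRIC RUIJSENAARS–SCHNEIDER MODEL

Claude

*Autonomous unpublished manuscript*

**Abstract.** The wave functions of the $n$-particle compactified trigonometric Ruijsenaars–Schneider model are Macdonald polynomials with $t^nq^M=1$, restricted to a finite lattice. Their trilinear sums are the structure constants of the refined Verlinde algebra. We prove that these sums obey the fusion rules of the $\mathfrak{su}(n)$ Wess–Zumino–Witten model at level $M$: a sum vanishes for all couplings if and only if the fusion multiplicity is zero. When the multiplicity is one, we prove that the sum is a product of ratios of sines of hook lengths, and that it is positive for every coupling. The proofs identify the sum with a local character of a Lagrangian subvariety in a product of three Hilbert schemes, taken at a triple of ideals on the curve $y^n=x^M$. Equations of this subvariety yield the quantum Horn inequalities, and their Hamiltonian flows show that it is smooth at the triples of multiplicity one.

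## Contents

1. Introduction
2. The three-point sums
3. Unions of subschemes of the plane
4. Selection rules
5. The product formula
6. Miscellanea

Appendix A. Fusion multiplicities and unitary matrices

## 1. Introduction

In [DV], van Diejen and Vinet solved the quantum version of Ruijsenaars' compactified $n$-particle system

$$H=\sum_{j=1}^n\cos p_j\prod_{k\ne j}\Big(1-\frac{\sin^2(\alpha g/2)}{\sin^2\frac{\alpha}{2}(x_j-x_k)}\Big)^{1/2},\qquad \alpha=\frac{2\pi}{M+ng}.\tag{1.1}$$

Here $g>0$ is the coupling and $M$ is a positive integer. The states are functions on the set $\Lambda_M^+$ of dominant weights of $\mathfrak{su}(n)$ of level at most $M$. The eigenfunctions are built from Macdonald polynomials $p_\lambda$ with $q=e^{i\alpha}$ and $t=e^{i\alpha g}$, which are orthogonal on $\Lambda_M^+$ for an explicit positive weight $\Delta$.

That paper evaluates all bilinear sums of wave functions. It also recalls the proposal of Gorsky and Nekrasov [GN] that the model is a gauged Wess–Zumino–Witten (WZW) theory. In a two-dimensional topological theory the remaining amplitudes are generated by the three-point function, which here is

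$$\mathcal N_{\mu\nu}^{\lambda}(g)=\frac1{\|p_\lambda\|^2}\sum_{\kappa\in\Lambda_M^+}p_\mu(\kappa)\,p_\nu(\kappa)\,\overline{p_\lambda(\kappa)}\,\Delta(\kappa).\tag{1.2}$$

At $g=1$ this is Verlinde's formula for the WZW fusion multiplicity $N_{\mu\nu}^\lambda$. For general $g$ it is an oscillating trigonometric sum with no known interpretation as a dimension. We show that the fusion rules nevertheless govern it, for all $n$ and $M$:

**(I)** $\mathcal N_{\mu\nu}^\lambda(g)$ vanishes for all $g>0$ if and only if $N_{\mu\nu}^\lambda=0$ (Theorem 4.3).

**(II)** If $N_{\mu\nu}^\lambda=1$, then $\mathcal N_{\mu\nu}^\lambda(g)$ is a product of ratios of sines of upper and lower hook lengths, and it is positive for all $g>0$ (Theorem 5.2).

The algebra with structure constants (1.2) goes back to Kirillov, Jr. [Ki] and Cherednik [C]. It is the Verlinde algebra of the refined Chern–Simons theory of Aganagic and Shakirov [AS]. Van Diejen and Görbe [DG] constructed its elliptic deformation and expressed the numbers (1.2) through Macdonald's $(q,t)$-Littlewood–Richardson coefficients.

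For $M$ large compared with the three weights, $N_{\mu\nu}^\lambda$ is a Littlewood–Richardson coefficient. Statements (I) and (II) then correspond to conjectures of Stanley on Jack polynomials [St, Sect. 8], for which see [Nq, AM, Mi]. Our subject is the truncation at finite level, where vanishing and factorization take place only on the curve $t^nq^M=1$. The Littlewood–Richardson coefficient can be nonzero when the fusion multiplicity is zero, and arbitrarily large when the fusion multiplicity is one.

The proof uses a Lagrangian variety $Z$ introduced by Grojnowski [Gr]. It is the closure of the graph of the operation of taking unions of finite subschemes of $\mathbb C^2$. Haiman's theorem [H] lets us read (1.2) from the local structure of $Z$ at a point formed by three ideals on the curve $y^n=x^M$. (Such curves also carry finite-dimensional modules of double affine Hecke algebras [VV].) We exhibit functions that vanish on $Z$ and whose values at this point are Gromov–Witten invariants of Grassmannians. This gives (I). For (II) we use one of these functions as a Hamiltonian. Its flow preserves $Z$ and breaks the point into smaller ones, so smoothness follows by induction.

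Sect. 2 relates (1.2) to Macdonald's scalar product, and Sect. 3 gives the geometric formula. Statements (I) and (II) are proved in Sects. 4 and 5. Sect. 6 contains consequences, an example, and the question that we leave open. The known results on fusion multiplicities that we use are stated in Appendix A, together with a lemma derived from them.

*Note:* We write $[u]=\sin(\alpha u/2)$, so that $[u]>0$ for $0<u<M+ng$. The particle number is called $N+1$ in [DV]. From Sect. 3 on, $x$ and $y$ are coordinates on an auxiliary plane.

## 2. The three-point sums

### 2.1. Notation

A *shape of type $(n,M)$* is a partition $\lambda=(\lambda_1,\dots,\lambda_n)$, with zero parts allowed, such that $\lambda_1-\lambda_n\le M$. The elements of $\Lambda_M^+$ are the shapes modulo $(1,\dots,1)$.

A *triple* $\sigma=(\mu,\nu,\lambda)$ consists of three shapes of the same type with $|\mu|+|\nu|=|\lambda|$. It is *normalized* if $\mu_n=\nu_n=0$. We write $N(\sigma)=N_{\mu\nu}^\lambda$ for the fusion multiplicity of $\mathfrak{su}(n)$ at level $M$, with $N(\sigma)=1$ if $n=1$.

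Let $P_\lambda$ be the monic Macdonald polynomial [M, Ch. VI]. For $\kappa\in\Lambda_M^+$ put

$$p_\lambda(\kappa)=P_\lambda(z_1,\dots,z_n;q,t),\qquad z_j=\exp i\alpha\Big(\kappa_j-\frac{|\kappa|}{n}+g\Big(\frac{n+1}2-j\Big)\Big),$$

$$\Delta(\kappa)=\prod_{j<k}\frac{[\kappa_j-\kappa_k+(k-j)g]}{[(k-j)g]}\prod_{i=0}^{\kappa_j-\kappa_k-1}\frac{[i+(k-j+1)g]}{[i+1+(k-j-1)g]} .$$

By [DV, Sect. 4], the $p_\lambda$ with $\lambda\in\Lambda_M^+$ are defined for all $g>0$ and form an orthogonal basis for the positive weight $\Delta$. Hence

$$p_\mu p_\nu=\sum_{\lambda\in\Lambda_M^+}\mathcal N_{\mu\nu}^\lambda(g)\,p_\lambda\quad\text{on }\Lambda_M^+,\qquad \mathcal N_{\mu\nu}^\lambda(1)=N_{\mu\nu}^\lambda.\tag{2.1}$$

Since $\alpha g=(2\pi-M\alpha)/n$, the sum (1.2) is a rational function of $e^{i\alpha/2n}$. It is analytic for $g>0$, and it either vanishes identically or has finitely many zeros there.

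### 2.2. Macdonald's structure constants

For a box with arm length $a$ and leg length $l$, put

$$c_\lambda=\prod_{\square\in\lambda}(1-q^at^{l+1}),\qquad c'_\lambda=\prod_{\square\in\lambda}(1-q^{a+1}t^l).$$

Let $\mathsf J_\lambda=c_\lambda P_\lambda$ be the integral form, whose coefficients are polynomials in $q,t$. Using Macdonald's scalar product, define

$$G_\sigma(q,t)=\langle \mathsf J_\mu \mathsf J_\nu,\mathsf J_\lambda\rangle_{q,t}.$$

The coefficient of $P_\lambda$ in $P_\mu P_\nu$ is $G_\sigma/(c_\mu c_\nu c'_\lambda)$. The next lemma is known (cf. [DG]); we include the short proof.

**Lemma 2.1** (Specialization). *Let $g$ be irrational. For a normalized triple $\sigma$,*

$$\mathcal N_{\mu\nu}^\lambda(g)=\frac{G_\sigma(q,t)}{c_\mu c_\nu c'_\lambda},\tag{2.2}$$

*the denominator is nonzero, and the quotient is real. If three weights are not represented by a normalized triple, then $\mathcal N_{\mu\nu}^\lambda(g)=0$.*

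*Proof.* For irrational $g$ we have $q^it^j=1$ only if $(i,j)\in\mathbb Z(M,n)$. So $c'_\lambda\neq0$ when $\lambda$ has at most $n$ rows, and $c_\lambda\ne0$ when it has at most $n-1$ rows. Adding a column of height $n$ multiplies $P_\lambda$ by $z_1\cdots z_n$. Thus every $P_\lambda$ in $n$ variables can be specialized, and so can the expansion of $P_\mu P_\nu$.

If $\lambda_1-\lambda_n>M$, the evaluation formula [M, VI (6.11)] for $p_\lambda(0)$ has the factor $1-t^nq^M=0$ in its numerator, and its denominator is nonzero. The symmetry relation [M, VI (6.6)] then shows that $p_\lambda$ vanishes on all of $\Lambda_M^+$. Comparing the remaining terms with (2.1) gives (2.2) and the last assertion. Reality follows from the invariance of $P_\lambda$ under $(q,t)\mapsto(q^{-1},t^{-1})$. □

## 3. Unions of subschemes of the plane

### 3.1. The variety $Z$

Let $\mathcal O=\mathbb C[x,y]$, and let $H_m$ be the Hilbert scheme of ideals of colength $m$ in $\mathcal O$. It is smooth and irreducible of dimension $2m$, and $dx\wedge dy$ induces a symplectic form $\omega_m$ on it. See [N] for the standard facts about $H_m$.

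For $m=m_1+m_2$ put

$$\mathcal H=H_{m_1}\times H_{m_2}\times H_m,\qquad \Omega=\omega_{m_1}+\omega_{m_2}-\omega_m .$$

Let $Z^\circ\subset\mathcal H$ consist of the triples $(I,J,I\cap J)$ for which $I\cap J$ defines $m$ distinct points. Let $Z$ be its closure, with the reduced structure. Three properties pass from $Z^\circ$ to $Z$.

**(Z1)** $Z$ is irreducible and Lagrangian, of dimension $2m$.

**(Z2)** On $Z$ the closed conditions $IJ\subset K\subset I\cap J$ hold scheme-theoretically. The zero-cycle of $K$ is the sum of those of $I$ and $J$.

**(Z3)** The analytic germ of $Z$ at $(I,J,K)$ is a product over the points of the support of $K$. Each factor is the germ of the corresponding variety $Z$ at the localized triple, and it is unaffected by a holomorphic change of coordinates at that point.

**Lemma 3.1** (Complete intersections). *$Z$ is smooth at each of its points $(I,J,K)$ for which $K$ is locally generated by two elements.*

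*Proof.* The algebra $\mathcal O/K$ is Gorenstein, so $(K:I)$ has colength $m_2$. By (Z2), $J=(K:I)$.

Let $(\varphi_I,\varphi_J,\varphi_K)$ be a tangent vector to $Z$, where $\varphi_I\in\operatorname{Hom}(I,\mathcal O/I)$ and likewise for $J$ and $K$. Suppose $\varphi_I=0$. The condition $K\subset I$ then puts $\varphi_K$ in $\operatorname{Hom}(K,I/K)$. This space has dimension $2m_2$, because $K/K^2$ is free of rank two over $\mathcal O/K$.

If also $\varphi_K=0$, the condition $IJ\subset K$ puts the deformation of $J$ inside the constant deformation of $(K:I)=J$, so $\varphi_J=0$. The tangent space therefore has dimension at most $2m_1+2m_2$. □

### 3.2. A character formula

Let $T=(\mathbb C^*)^2$ act so that the functions $x$ and $y$ have characters $q$ and $t^{-1}$. The fixed points of $H_m$ are the monomial ideals $I_\lambda=\bigoplus_{k\geq1} x^{\lambda_k}y^{k-1}\mathbb C[x]$. The monomials outside $I_\lambda$ will be called the *monomials of $\lambda$*. The cotangent space at $I_\lambda$ has character

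$$\sum_{\square\in\lambda}\big(q^{a+1}t^{l}+q^{-a}t^{-l-1}\big).\tag{3.1}$$

Let $X_m\subset H_m\times(\mathbb C^2)^m$ be the reduced variety of pairs consisting of an ideal and an ordering $(\zeta_1,\dots,\zeta_m)$ of its zero-cycle. We use Haiman's theorem [H] in the following form. The variety $X_m$ is Cohen–Macaulay, and it is finite and flat over $H_m$. The coordinate ring $R_I$ of the fiber over $I$ is the regular representation of $S_m$. For $I=I_\lambda$ its graded Frobenius characteristic is, in plethystic notation,

$$t^{-\sum_k(k-1)\lambda_k}\,\mathsf J_\lambda\big[X/(1-t)\big].\tag{3.2}$$

The construction below is modeled on Arinkin's Poincaré sheaf [Ar].

**Proposition 3.2** (Resolution). *There is a finite complex of $T$-equivariant vector bundles on $\mathcal H$ that resolves a line bundle $\mathcal K$ on $Z$. The alternating sum of the characters of its fibers at $(I_\mu,I_\nu,I_\lambda)$ is $G_\sigma(q,t)$, up to a sign and a power of $t$.*

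*Proof.* Let $Y\subset X_{m_1}\times X_{m_2}\times X_m$ be defined by the $2m$ equations saying that the ordered list of points on the third factor is the concatenation of the first two lists.

Consider the stratum of $(\mathbb C^2)^m$ on which the points coincide in $r$ prescribed groups. Suppose that $r'$ of these groups meet both the first $m_1$ and the last $m_2$ indices. The ideals of colength $k\ge1$ supported at one given point form a variety of dimension $k-1$. So the part of $Y$ over this stratum has dimension

$$2r+(m-r-r')+(m-r)=2m-r'.\tag{3.3}$$

Thus $Y$ has codimension $2m$ in a Cohen–Macaulay variety. It is therefore Cohen–Macaulay of pure dimension $2m$, and the Koszul complex resolves $\mathcal O_Y$.

Push this complex down to $\mathcal H$ and take the sign-isotypic part for $\Gamma=S_{m_1}\times S_{m_2}$. We obtain a resolution by vector bundles of a sheaf $\mathcal K$. As a direct summand of the direct image of $\mathcal O_Y$, it is Cohen–Macaulay of pure dimension $2m$.

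We now find its support. The fiber of $\mathcal K$ at $(I,J,K)$ is the sign part of a common quotient of $R_I\otimes R_J$ and $R_K$. Hence it has dimension at most one.

Since $X_{m_1}$ is reduced, each $\zeta_j$ maps it into the universal subscheme. So $f(\zeta_j)=0$ in $R_I$ for all $f\in I$. Consequently the sign part of $R_I$ is spanned by $\det(f_i(\zeta_j))$, where $f_1,\dots,f_{m_1}$ is any basis of $\mathcal O$ modulo $I$. If $K\not\subset I$, we may take $f_1\in K$. The determinant then vanishes in $R_K$, and the fiber of $\mathcal K$ is zero. The same applies to $J$. Therefore $K\subset I\cap J$ on the support of $\mathcal K$.

By (3.3), the ideals $I$ and $J$ have disjoint supports at a general point of each component of this support. There $K=I\cap J$, so the support lies in $Z$. Over $Z^\circ$ the scheme $Y$ is a $\Gamma$-torsor, so $\mathcal K$ is a line bundle on $Z^\circ$. Having no embedded components, $\mathcal K$ is annihilated by the ideal of $Z$. It is locally cyclic with support $Z$, so it is a line bundle on $Z$.

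Finally, tensoring with the Koszul complex acts on Frobenius characteristics by $X\mapsto X(1-q)(1-t^{-1})$. By (3.2) and Frobenius reciprocity, the alternating character is a power of $t$ times the Hall scalar product

$$\Big\langle \omega\,(\mathsf J_\mu \mathsf J_\nu)\Big[\frac X{1-t}\Big],\ \mathsf J_\lambda\Big[-\frac{X(1-q)}{t}\Big]\Big\rangle=(-t)^{-m}\,G_\sigma(q,t),$$

where $\omega$ is the standard involution. □

### 3.3. Ideals on the curve $y^n=x^M$

Let $S=\{t^nq^M=1\}\subset T$. For a shape $\lambda$ of type $(n,M)$ and $e\in\mathbb C$, put

$$I_\lambda(e)=(y^n-ex^M)+\bigoplus_{k=1}^n x^{\lambda_k}y^{k-1}\mathbb C[x].$$

This is an ideal because $\lambda_1\le\lambda_n+M$. It is fixed by $S$, the monomials of $\lambda$ form a basis modulo it, and $I_\lambda(0)=I_\lambda$. To a triple $\sigma$ we attach the point

$$z_\sigma=\big(I_\mu(1),I_\nu(1),I_\lambda(1)\big)\in\mathcal H .$$

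**Proposition 3.3** (Local character). *If $z_\sigma\notin Z$, then $G_\sigma$ vanishes on $S$. If $z_\sigma$ is a smooth point of $Z$, then on $S$*

$$G_\sigma=\pm q^it^j\prod_{\square\in\mu,\nu,\lambda}(1-w_\square)$$

*for some integers $i,j$ and some choice of $w_\square\in\{q^{a+1}t^l,\ q^at^{l+1}\}$ for each box of each of the three diagrams.*

*Proof.* The line $e\mapsto(I_\mu(e),I_\nu(e),I_\lambda(e))$ is fixed pointwise by $S$. Along it, the $S$-character of the fiber of an equivariant vector bundle is constant. So on $S$ we may compute the character in Proposition 3.2 at $z_\sigma$, and the cotangent character there is still given by (3.1).

If $z_\sigma\notin Z$, the complex is exact near $z_\sigma$, and the character is zero.

If $Z$ is smooth at $z_\sigma$, the character is that of the fiber of $\mathcal K$ times $\prod(1-w)$, taken over the weights $w$ of the conormal space. The symplectic form pairs a weight $w$ with $qt^{-1}/w$, and each box in (3.1) contributes one such pair. The conormal space is Lagrangian and $S$-stable. Hence, from each unordered pair $\{w,qt^{-1}/w\}$, it contains as many weights as there are boxes contributing that pair. We can therefore assign one conormal weight to each box. □

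*Remark.* The $I_\lambda(1)$ are exactly the ideals of finite colength in $\mathcal O/(y^n-x^M)$ that are spanned by monomials. Interchanging $x$ and $y$ therefore turns $\lambda$ into a *dual shape* $\lambda^\dagger$ of type $(M,n)$. If $\lambda$ is extended by $\lambda_{k+n}=\lambda_k-M$, then

$$\lambda^\dagger_j=\#\{k\ge1:\lambda_k\ge j\},\qquad 1\le j\le M.\tag{3.4}$$

The interchange preserves $Z$ and maps $z_\sigma$ to $z_{\sigma^\dagger}$, where $\sigma^\dagger=(\mu^\dagger,\nu^\dagger,\lambda^\dagger)$.

## 4. Selection rules

### 4.1. Equations for $Z$

Fix $0<r<n$. All exterior powers are taken over $\mathbb C[x]$. Identify $\bigwedge^r\mathcal O$ with the alternating polynomials in $\mathbb C[x][y_1,\dots,y_r]$, and define

$$u*v=uv\Big/\prod_{i<j}(y_j-y_i).$$

For $A=\{a_1<\dots<a_r\}\subset\{1,\dots,n\}$ put $y_A=y^{a_1-1}\wedge\dots\wedge y^{a_r-1}$ and $\lambda_A=\sum_{k\in A}\lambda_k$. Let $X_A$ be the Schubert class of the Grassmannian $\mathrm{Gr}(r,n)$ with partition $(a_r-r,\dots,a_1-1)$.

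Write $Q_{AB}^{C,d}$ for the coefficient of $X_C$ in the degree $d$ part of the quantum product of $X_A$ and $X_B$. The degree $d$ is determined by $A,B,C$. The rim hook rule [BCF] states that

$$y_A*y_B=\sum_C(-1)^{(r-1)d}\,Q_{AB}^{C,d}\,x^{dM}y_C\qquad\text{in }\textstyle\bigwedge^r\big(\mathcal O/(y^n-x^M)\big).\tag{4.1}$$

We call $(A,B,C,d)$ a *Horn datum* if $Q_{AB}^{C,d}\ne0$.

Let $\sigma$ be a triple of type $(n,M)$. Let $U\subset\mathcal H$ be the open set on which the monomials of $\mu,\nu,\lambda$ are bases modulo $I,J,K$ respectively. It contains $z_\sigma$.

On $U$, and for $1\le k\le n$, subtract from $x^{\mu_k}y^{k-1}$ the combination of monomials of $\mu$ that is congruent to it modulo $I$. This gives elements $f^I_k\in I$. Define $f^J_k\in J$ and $f^K_k\in K$ in the same way. Applying the same procedure to $y^n-x^M$ modulo $K$ gives an element $F\in K$, which is monic of degree $n$ in $y$.

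The coefficient matrix of $f^K_1,\dots,f^K_n$ in the basis $1,y,\dots,y^{n-1}$ has a determinant that is monic of degree $|\lambda|$ in $x$. Comparing colengths, we see that these elements form a $\mathbb C[x]$-basis of $K/(F)$. Write $f^I_A=f^I_{a_1}\wedge\dots\wedge f^I_{a_r}$, and similarly for $J$ and $K$. Define rational functions of $x$ by

$$f^I_A*f^J_B=\sum_C\Phi_{AB}^C(x)\,f^K_C\qquad\text{in }\textstyle\bigwedge^r(\mathcal O/(F))\otimes\mathbb C(x).\tag{4.2}$$

Because the determinant is monic, the coefficients of the Laurent expansion of $\Phi_{AB}^C$ at $x=\infty$ are regular functions on $U$.

**Lemma 4.1** (Polynomiality). *The coefficients of the negative powers of $x$ in $\Phi_{AB}^C$ vanish on $Z\cap U$.*

*Proof.* It suffices to treat the dense set of points of $Z^\circ\cap U$ whose $m$ points have distinct $x$-coordinates. Localize $\mathbb C[x]$ at any $x_0\in\mathbb C$. One of $I,J$ becomes the unit ideal, say $J$, and then $I$ and $K$ become equal. So $f^I_A\in\bigwedge^rK$ after localization.

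Multiplication by $y_1^k+\dots+y_r^k$ acts on $\bigwedge^r\mathcal O$ as the derivation induced by $y^k$. Hence $\bigwedge^rK$ is stable under all symmetric polynomials, and $f^I_A*f^J_B\in\bigwedge^rK$. Reducing modulo $F$ shows that $\Phi_{AB}^C$ has no pole at $x_0$. It is therefore a polynomial. □

**Proposition 4.2** (Quantum Horn inequalities). *If $z_\sigma\in Z$, then*

$$\lambda_C\le\mu_A+\nu_B+dM\tag{4.3}$$

*for every Horn datum. Consequently $N(\sigma)\ge1$.*

*Proof.* At $z_\sigma$ we have $F=y^n-x^M$ and $f^I_k=x^{\mu_k}y^{k-1}$, and similarly for $J$ and $K$. By (4.1),

$$\Phi_{AB}^C=\pm\,Q_{AB}^{C,d}\,x^{\mu_A+\nu_B+dM-\lambda_C}.\tag{4.4}$$

Lemma 4.1 makes the exponent nonnegative. The last assertion is (F3) of Appendix A. □

### 4.2. The vanishing theorem

**Theorem 4.3** (Selection rules). *Let $\mu,\nu,\lambda\in\Lambda_M^+$. If $N_{\mu\nu}^\lambda=0$, then $\mathcal N_{\mu\nu}^\lambda(g)=0$ for all $g>0$. If $N_{\mu\nu}^\lambda\neq0$, then $\mathcal N_{\mu\nu}^\lambda(g)\ne0$ for all but finitely many $g>0$.*

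*Proof.* The second assertion follows from (2.1) and the remark after it. For the first, continuity and Lemma 2.1 allow us to assume that $g$ is irrational and that $\sigma=(\mu,\nu,\lambda)$ is a normalized triple. By Proposition 4.2, $z_\sigma\notin Z$. So $G_\sigma$ vanishes on $S$ by Proposition 3.3. The parameters $(e^{i\alpha},e^{i\alpha g})$ lie in $S$, and (2.2) gives the result. □

*Remarks.* i. In terms of symmetric functions, the result says that for a normalized triple *the Laurent polynomial $\langle \mathsf J_\mu \mathsf J_\nu,\mathsf J_\lambda\rangle_{q,t}$ is divisible by $1-t^nq^M$ if and only if the fusion multiplicity at level $M$ is zero.*

ii. The equations (4.2) were suggested by the coordinates, valued in three exterior powers, on the varieties of Moore and Tachikawa [MT]. Nothing about those varieties is used here.

## 5. The product formula

### 5.1. Smoothness

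The *blocks* of a shape $\lambda$ are the classes of indices $k\in\{1,\dots,n\}$ with the same value of $\lambda_k$ modulo $M$. A Horn datum is *tight* for $\sigma$ if (4.3) is an equality. It is *uniform* if $A$, $B$ and $C$ contain exactly the fraction $r/n$ of every block of $\mu$, $\nu$ and $\lambda$ respectively.

Lemma A.1 in the appendix shows that if $N(\sigma)=1$ and $\lambda$ has at least two blocks, then $\sigma$ or $\sigma^\dagger$ has a tight datum that is not uniform.

**Proposition 5.1** (Smoothness). *If $z_\sigma\in Z$ and $N(\sigma)=1$, then $Z$ is smooth at $z_\sigma$.*

*Proof.* We use induction on $|\lambda|+n+M$.

*Step 1: reductions.* If $\lambda$ has one block, then $I_\lambda(1)$ is generated by $y^n-x^M$ and one monomial, and Lemma 3.1 applies. This covers the cases $n=1$, $M=1$ and $\lambda=0$.

Otherwise, by Lemma A.1, (F1) and the symmetry $x\leftrightarrow y$, we may assume that $\sigma$ has a tight datum $(A,B,C,d)$ that is not uniform.

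Suppose that $\lambda_n=0$. Then $\lambda_1\le M$, and $\mu,\nu\subset\lambda$ by (Z2). So $\sigma$ is also a triple of type $(n-1,M)$, with the same point $(I_\mu,I_\nu,I_\lambda)$ and the same dual partitions. Its multiplicity in this type is at least one by Proposition 4.2. It is at most one by (F1) and (F2), as we see by adding the zero triple of level one to the dual triple. The induction hypothesis applies. We may therefore assume $\lambda_n>0$.

*Step 2: a Hamiltonian.* Let $h$ be the coefficient of $x^{-1}$ in $\Phi_{AB}^C$. It is regular on $U$ and vanishes on $Z$. Let

$$h_0=\operatorname{tr}_{\mathcal O/I}x+\operatorname{tr}_{\mathcal O/J}x-\operatorname{tr}_{\mathcal O/K}x .$$

The Hamiltonian flow of $h_0$ translates all three ideals in the $y$-direction. We claim that $dh$ is not a multiple of $dh_0$ at $z_\sigma$.

Let $u\in\mathbb C^n$ be constant on the blocks of $\mu$, with $u_k=0$ whenever $\mu_k=0$. Keep the generator $y^n-x^M$ of $I_\mu(1)$, and replace each $x^{\mu_k}$ by $x^{\mu_k}(1+\delta u_k/x)$, where $\delta^2=0$. The conditions on $u$ ensure that this is a first-order deformation of the ideal. Deform the other two ideals by vectors $v$ and $w$ in the same way.

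By (4.1), (4.2) and tightness, the derivative of $h$ in this direction is a nonzero constant times $u_A+v_B-w_C$. The derivative of $h_0$ is $-\sum_k(u_k+v_k-w_k)$. If the claim were false, there would be a constant $\theta$ such that

$$u_A+v_B-w_C=\theta\sum_k(u_k+v_k-w_k)$$

for all such $u,v,w$.

Since $\lambda_n>0$, the value of $w$ on each block is arbitrary. So $C$ contains the fraction $\theta$ of every block of $\lambda$, which forces $\theta=r/n$. Likewise $A$ contains the fraction $r/n$ of every block of $\mu$, except possibly the one block containing zero parts. Since $|A|=r$, that block is no exception. The same holds for $B$. The datum would then be uniform, and the claim is proved.

*Step 3: the flow.* Let $\gamma(s)$ be the holomorphic trajectory of the Hamiltonian $h$ with $\gamma(0)=z_\sigma$. Since $Z$ is Lagrangian and $h$ vanishes on it, the Hamiltonian vector field is tangent to the smooth part of $Z$. Its flow therefore preserves $Z$, and the germs of $Z$ at $z_\sigma$ and at $\gamma(s)$ are isomorphic. By Step 2 there are arbitrarily small $s$ for which $\gamma(s)$ is not a $y$-translate of $z_\sigma$. It suffices to prove smoothness at such a point.

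Let $\tau\in S$ act by $(x,y)\mapsto(\tau_1x,\tau_2y)$, with $|\tau_1|=|\tau_2|=1$ and $\tau_1^M=\tau_2^n$. The function $\Phi_{AB}^C$ of the point of $U$ and of $x$ is semi-invariant under $S$. By (4.4) it is a nonzero constant at the fixed point $z_\sigma$, so it is invariant. Thus $h\circ\tau=\tau_1h$. Since $\tau^*\Omega=\tau_1\tau_2\Omega$, we get

$$\tau\gamma(s)=\gamma(\tau_2s).\tag{5.1}$$

Let $F_s$ be the polynomial $F$ at $\gamma(s)$. By (5.1), $F_{\tau_2s}(\tau_1x,\tau_2y)=\tau_2^nF_s(x,y)$. A monomial $x^iy^js^k$ can therefore occur in $F_s$ only if $(i,j+k)$ is $(0,n)$ or $(M,0)$. So for our fixed $s$,

$$F_s=p(y)-x^M,\qquad p\text{ monic of degree }n .$$

All three ideals of $\gamma(s)=(I,J,K)$ contain $F_s$, by (Z2). By (5.1) with $\tau_2=1$, they are stable under multiplying $x$ by $M$-th roots of unity. Hence

$$K=(F_s)+\bigoplus_{j=1}^Mx^{j-1}E_j(y)\,\mathbb C[y],\qquad E_{j+1}\mid E_j,\quad E_1\mid pE_M .\tag{5.2}$$

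The dimensions of the isotypic parts of $\mathcal O/K$ are constant along $\gamma$, so $\deg E_j=\lambda_j^\dagger$. The ideals $I$ and $J$ have the same form.

*Step 4: the pieces.* We apply (Z3) at $\gamma(s)$. At points with $x\neq0$ the curve $F_s=0$ is smooth, so Lemma 3.1 applies there.

Let $\eta$ be a root of $p$ of multiplicity $n_\eta$, and choose a local coordinate $y'$ at $\eta$ with $p=(y')^{n_\eta}$. By (5.2), the three ideals localized at $(0,\eta)$ are generated by monomials in $x,y'$ on the curve $(y')^{n_\eta}=x^M$. They form the point $z_{\sigma_\eta}$ of a triple $\sigma_\eta$ of type $(n_\eta,M)$, whose third dual shape has parts $\operatorname{ord}_\eta E_j$. This point lies in the corresponding variety $Z$. So $N(\sigma_\eta)\ge1$ by Proposition 4.2.

Away from the roots of $p$, the divisibilities in (5.2) show that all the $E_j$ vanish to the same order. Therefore $\sigma^\dagger=\sum_\eta\sigma_\eta^\dagger$ as triples of $\mathfrak{su}(M)$ weights, and the levels $n_\eta$ add up to $n$. By (F1) and (F2), $N(\sigma_\eta)=1$ for every $\eta$.

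Each $\sigma_\eta$ has $n_\eta\le n$ and $|\lambda_\eta|\le|\lambda|$. If both were equalities, $\gamma(s)$ would be the translate of $z_\sigma$ by $(0,\eta)$, which we excluded. So the induction hypothesis applies to every $\sigma_\eta$. All factors in (Z3) are smooth, and hence $Z$ is smooth at $\gamma(s)$. □

### 5.2. The formula

For a box with arm $a$ and leg $l$ in a given diagram, put

$$b(\square)=\frac{[a+(l+1)g]}{[a+1+lg]}.$$

If $a<M$ and $l<n$, both sines are positive for all $g>0$, and $b(\square)=1$ at $g=1$.

**Theorem 5.2** (Product formula). *Let $\sigma=(\mu,\nu,\lambda)$ be a normalized triple. Then $N_{\mu\nu}^\lambda=1$ if and only if there are sets $D_\mu,D_\nu,D_\lambda$ of boxes of the three diagrams, all with arm less than $M$, such that for all $g>0$*

$$\mathcal N_{\mu\nu}^\lambda(g)=\frac{\prod_{\square\in D_\lambda}b(\square)}{\prod_{\square\in D_\mu}b(\square)\prod_{\square\in D_\nu}b(\square)} .\tag{5.3}$$

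*In that case $\mathcal N_{\mu\nu}^\lambda(g)>0$ for all $g>0$.*

*Proof.* If (5.3) holds, setting $g=1$ gives $N(\sigma)=1$.

Conversely, let $N(\sigma)=1$. By (2.1) and (2.2), $G_\sigma$ does not vanish identically on $S$. So $z_\sigma\in Z$ by Proposition 3.3, and it is a smooth point by Proposition 5.1.

Insert the product of Proposition 3.3 into (2.2), and use $|1-q^it^j|=2\,|[i+jg]|$. Since $\mathcal N^\lambda_{\mu\nu}$ is real and analytic, we obtain (5.3) up to a constant sign. Here $D_\mu,D_\nu,D_\lambda$ consist of the boxes whose factor $1-w_\square$ is not the one occurring in $c_\mu c_\nu c'_\lambda$.

It remains to exclude boxes with arm $a\ge M$. These occur only in $\lambda$. Such a box lies in a column of height $n$, because $\lambda_1-\lambda_n\le M$. If it is in row $i$ and we put $j=a+1-M$, then

$$b(\square)=\frac{[\,j-1-(i-1)g\,]}{[\,j-ig\,]} .$$

We have $1\le i\le n$, and $1\le j\le M$ because $\lambda_1\le\mu_1+\nu_1\le2M$. The case $i=j=1$ cannot occur in $D_\lambda$, since the product is not identically zero. On $g>0$ the denominator has exactly one zero, a simple one at $j/i$. The numerator has at most one, a simple one at $(j-1)/(i-1)$.

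The function $\mathcal N^\lambda_{\mu\nu}$ has no poles for $g>0$. So, as we run over the boxes of $D_\lambda$ with $a\ge M$, the numbers $j/i$ and the numbers $(j-1)/(i-1)$ form the same multiset. But

$$\Big|\log\frac{j-1}{i-1}\Big|\ge\Big|\log\frac ji\Big|,$$

with equality only for $i=j$. Hence $i=j$ for all these boxes. Letting $g\to1$ gives $1=\prod(j-1)/j$, so there are no such boxes. The sign in (5.3) is fixed by the value at $g=1$. □

## 6. Miscellanea

### 6.1. Transition amplitudes

The normalized eigenfunctions of the model are $\Psi_\lambda=\Delta^{1/2}p_\lambda/\|p_\lambda\|$. By (2.1),

$$(p_\nu\Psi_\mu,\Psi_\lambda)=\frac{\|p_\lambda\|}{\|p_\mu\|}\,\mathcal N_{\mu\nu}^\lambda(g).$$

Thus, at any coupling, the observable $p_\nu$ induces only transitions that the WZW fusion rules allow.

By the symmetry $\Psi_\lambda(\kappa)=\Psi_\kappa(\lambda)$ of [DV], the same numbers are the hopping amplitudes, from site $\mu$ to site $\lambda$, of the quantum integral with eigenvalues $p_\nu(\kappa)$. For fundamental weights $\nu$, Theorems 4.3 and 5.2 recover the vanishing boundary conditions and the positivity of the Hamiltonians in [DV, Sect. 3.2].

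### 6.2. A three-particle example

Take $n=3$, $M=2k$, $\mu=\nu=(2k,k,0)$ and $\lambda=(3k,2k,k)$. The Littlewood–Richardson coefficient is $k+1$ and the fusion multiplicity is one, so Theorem 5.2 applies for every $k$. For $k=1$, a direct computation with the Pieri rule and the identity $[u]=[2+3g-u]$ gives

$$\mathcal N_{\mu\nu}^\lambda(g)=\Big(\frac{[1]\,[2+g]}{[g]\,[1+2g]}\Big)^2 .$$

This is (5.3) with $D_\lambda$ empty, and with $D_\mu$ and $D_\nu$ each consisting of two boxes, having $(a,l)=(0,0)$ and $(1,1)$.

### 6.3. More points and higher genus

Put $\mathcal N_0=\sum_\kappa\Delta(\kappa)$. The refined Verlinde sum in genus $k$ with weights $\lambda^1,\dots,\lambda^s$ is

$$\sum_{\kappa\in\Lambda_M^+}\Big(\frac{\mathcal N_0}{\Delta(\kappa)}\Big)^{k-1}p_{\lambda^1}(\kappa)\cdots p_{\lambda^s}(\kappa).\tag{6.1}$$

Completeness of the basis gives $\mathcal N_0/\Delta=\sum_\lambda\mathcal N_0\|p_\lambda\|^{-2}|p_\lambda|^2$. By [DV, (4.15a), (4.17)], each $\overline{p_\lambda}$ is again a basis element, and $\mathcal N_0\|p_\lambda\|^{-2}$ is a positive product of ratios of sines that equals one at $g=1$.

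Expanding with (2.1) writes (6.1) as a sum of products of these factors and of three-point sums. At $g=1$ the terms are nonnegative integers whose sum is the dimension of the space of conformal blocks. So (6.1) vanishes identically exactly when that space is zero. It is a positive product of ratios of sines when that space has dimension one.

### 6.4. Higher multiplicities

We have not proved that $\mathcal N_{\mu\nu}^\lambda(g)>0$ when $N_{\mu\nu}^\lambda\ge2$. In that case Theorem 4.3 still allows finitely many exceptional couplings. As $M\to\infty$, such positivity would give nonnegativity of all Jack structure constants for positive parameter, which is the numerical form of [St, Conjecture 8.3].

The sets of boxes in (5.3) are determined through the conormal space of $Z$. We give no closed combinatorial rule for them.

## Appendix A. Fusion multiplicities and unitary matrices

A *real triple* of type $(n,M)$ is defined like a triple, but with weakly decreasing real parts. For a real triple $\sigma$, let $\mathcal M(\sigma)$ be the set of pairs $(V,W)$ in $U(n)$, up to simultaneous conjugation, such that $V$, $W$ and $VW$ have eigenvalues $e^{2\pi i\mu_k/M}$, $e^{2\pi i\nu_k/M}$ and $e^{2\pi i\lambda_k/M}$ respectively.

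By the Mehta–Seshadri theorem ([MS]; see [AW, B1] for genus zero), $\mathcal M(\sigma)$ is a moduli space of semistable parabolic bundles of parabolic degree zero on $\mathbb P^1$ with three marked points. The Jordan–Hölder factors of a bundle correspond to the irreducible summands of the pair.

If $\sigma$ has type $(n,M)$, we regard $k\sigma$ as having type $(n,kM)$. We use four known results.

**(F1)** *Level-rank duality* [GW, NT]. For every triple, $N(\sigma)=N(\sigma^\dagger)$.

**(F2)** *Monotonicity.* Let $\sigma_1,\dots,\sigma_k$ be triples of types $(n,M_1),\dots,(n,M_k)$ with all $N(\sigma_i)\ge1$. Then their sum, taken at level $\sum M_i$, has multiplicity at least $N(\sigma_1)$. Indeed, by [P, LS] the multiplicities are dimensions of spaces of sections of line bundles on one integral stack, and these line bundles depend additively on the weights and the level.

**(F3)** *Quantum Horn inequalities and saturation.* For a real triple, $\mathcal M(\sigma)$ is nonempty if and only if (4.3) holds for every Horn datum [AW, B1]. For an integral triple, this is equivalent to $N(\sigma)\ge1$ [B2].

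**(F4)** *Rigidity* ([B3]; the classical case is due to [KTW]). If $N(\sigma)=1$, then $N(k\sigma)=1$ for all $k\ge1$. These numbers are the dimensions of the spaces of sections of the powers of an ample line bundle on $\mathcal M(\sigma)$, so $\mathcal M(\sigma)$ is then a single point.

For Littlewood–Richardson coefficients, the idea of reducing a triple of multiplicity one either directly or after transposition is due to Bercovici, Collins, Dykema, Li and Timotin [BCDLT]. The passage between weights and dual unitary local systems follows Belkale [B3].

**Lemma A.1** (Reducibility). *If $N(\sigma)=1$ and $\lambda$ has at least two blocks, then $\sigma$ or $\sigma^\dagger$ has a tight Horn datum that is not uniform.*

*Proof.* Suppose that all tight data of $\sigma$ and of $\sigma^\dagger$ are uniform. Call a perturbation of a triple *admissible* if it is constant on blocks and preserves $|\mu|+|\nu|=|\lambda|$. Such a perturbation keeps every uniform tight inequality tight. There are finitely many Horn data. So by (F3), $\mathcal M$ remains nonempty after every small admissible perturbation of $\sigma$ or of $\sigma^\dagger$.

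By (F1) and (F4), $\mathcal M(\sigma^\dagger)$ consists of a single pair $\mathbf V$. The *multiplicity vector* of a pair $(V,W)$ lists the multiplicities of the eigenvalues of $V$, $W$ and $VW$. We first show that each irreducible summand of $\mathbf V$ has multiplicity vector proportional to that of $\mathbf V$.

For this step, multiply the matrices by scalars so that no eigenvalue equals one. Small admissible perturbations $\varepsilon$ are then exactly the small changes of parabolic weights that preserve the flag types and the total parabolic degree. Bundles of fixed rank and degree with flags of fixed types form an irreducible stack, and semistability is an open condition. So for small rational $\varepsilon$ some bundle is semistable for $\sigma^\dagger$, $\sigma^\dagger+\varepsilon$ and $\sigma^\dagger-\varepsilon$ simultaneously.

Take a Jordan–Hölder filtration of this bundle for $\sigma^\dagger$. Each term has parabolic degree zero, and has degree at most zero after both perturbations. Its degree is therefore unchanged by $\varepsilon$, and the same holds for the successive quotients, which are the summands of $\mathbf V$. Thus every $\varepsilon$ orthogonal to the multiplicity vector of $\mathbf V$ is orthogonal to that of each summand. This proves the proportionality.

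Since $\lambda$ has at least two blocks, there is a small rational vector $w\ne0$ with sum zero that is constant on these blocks. Choose $k$ with $kw$ integral, and put

$$\sigma_\pm=(k\mu,\ k\nu,\ k\lambda\pm kw)$$

at level $kM$. If necessary, add the same multiple of $(1,\dots,1)$ to the first and third entries to make them partitions. By (F3) and (F1) there are pairs $\mathbf V_\pm\in\mathcal M(\sigma_\pm^\dagger)$.

By (3.4), the eigenvalue $e^{2\pi ij/n}$ occurs in the conjugacy class attached to $\lambda^\dagger$ with multiplicity $\lambda_j-\lambda_{j+1}$. Here $1\le j\le n$ and $\lambda_{n+1}=\lambda_1-M$. These numbers are additive in the shape and the level. Hence both $\mathbf V_+\oplus\mathbf V_-$ and $\mathbf V^{\oplus2k}$ belong to $\mathcal M((2k\sigma)^\dagger)$.

By (F4) and (F1), $N((2k\sigma)^\dagger)=1$, so this space is a single point. It follows that $\mathbf V_+$ is a direct sum of irreducible summands of $\mathbf V$. Its multiplicity vector is then $k$ times that of $\mathbf V$. This forces $w_j=w_{j+1}$ for all $j$, so $w=0$, a contradiction. □

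## References

[AS] M. Aganagic and S. Shakirov, Knot homology and refined Chern–Simons index, *Commun. Math. Phys.* 333 (2015).

[AW] S. Agnihotri and C. Woodward, Eigenvalues of products of unitary matrices and quantum Schubert calculus, *Math. Res. Lett.* 5 (1998).

[AM] P. Alexandersson and R. Mickler, New cases of the strong Stanley conjecture, arXiv:2309.13870.

[Ar] D. Arinkin, Autoduality of compactified Jacobians for curves with plane singularities, *J. Algebraic Geom.* 22 (2013).

[B1] P. Belkale, Local systems on $\mathbb P^1-S$ for $S$ a finite set, *Compositio Math.* 129 (2001).

[B2] P. Belkale, Quantum generalization of the Horn conjecture, *J. Amer. Math. Soc.* 21 (2008).

[B3] P. Belkale, Rigid local systems and the multiplicative eigenvalue problem, *Ann. of Math.* 195 (2022).

[BCDLT] H. Bercovici, B. Collins, K. Dykema, W. S. Li and D. Timotin, Intersections of Schubert varieties and eigenvalue inequalities in an arbitrary finite factor, *J. Funct. Anal.* 258 (2010).

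[BCF] A. Bertram, I. Ciocan-Fontanine and W. Fulton, Quantum multiplication of Schur polynomials, *J. Algebra* 219 (1999).

[C] I. Cherednik, *Double Affine Hecke Algebras*, Cambridge University Press, 2005.

[DG] J. F. van Diejen and T. Görbe, Elliptic Ruijsenaars difference operators, symmetric polynomials, and Wess–Zumino–Witten fusion rings, arXiv:2106.14919.

[DV] J. F. van Diejen and L. Vinet, The quantum dynamics of the compactified trigonometric Ruijsenaars–Schneider model, *Commun. Math. Phys.* 197 (1998).

[GW] F. Goodman and H. Wenzl, Littlewood–Richardson coefficients for Hecke algebras at roots of unity, *Adv. Math.* 82 (1990).

[GN] A. Gorsky and N. Nekrasov, Relativistic Calogero–Moser model as gauged WZW theory, *Nucl. Phys. B* 436 (1995).

[Gr] I. Grojnowski, Instantons and affine algebras I: The Hilbert scheme and vertex operators, *Math. Res. Lett.* 3 (1996).

[H] M. Haiman, Hilbert schemes, polygraphs and the Macdonald positivity conjecture, *J. Amer. Math. Soc.* 14 (2001).

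[Ki] A. Kirillov, Jr., On an inner product in modular tensor categories, *J. Amer. Math. Soc.* 9 (1996).

[KTW] A. Knutson, T. Tao and C. Woodward, The honeycomb model of $GL_n(\mathbb C)$ tensor products II, *J. Amer. Math. Soc.* 17 (2004).

[LS] Y. Laszlo and C. Sorger, The line bundles on the moduli of parabolic $G$-bundles over curves and their sections, *Ann. Sci. École Norm. Sup.* 30 (1997).

[M] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford University Press, 1995.

[MS] V. B. Mehta and C. S. Seshadri, Moduli of vector bundles on curves with parabolic structures, *Math. Ann.* 248 (1980).

[Mi] R. Mickler, Hidden structure of Jack Littlewood–Richardson coefficients, arXiv:2605.10608.

[MT] G. Moore and Y. Tachikawa, On 2d TQFTs whose values are holomorphic symplectic varieties, arXiv:1106.5698.

[N] H. Nakajima, *Lectures on Hilbert Schemes of Points on Surfaces*, American Mathematical Society, 1999.

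[NT] T. Nakanishi and A. Tsuchiya, Level-rank duality of WZW models in conformal field theory, *Commun. Math. Phys.* 144 (1992).

[Nq] Y. Naqvi, A product formula for certain Littlewood–Richardson coefficients for Jack and Macdonald polynomials, arXiv:1406.3391.

[P] C. Pauly, Espaces de modules de fibrés paraboliques et blocs conformes, *Duke Math. J.* 84 (1996).

[St] R. P. Stanley, Some combinatorial properties of Jack symmetric functions, *Adv. Math.* 77 (1989).

[VV] M. Varagnolo and E. Vasserot, Finite-dimensional representations of DAHA and affine Springer fibers: the spherical case, *Duke Math. J.* 147 (2009).
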